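\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\Sd}{{\mathbb{S}^{d-1}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\GSBD}{\operatorname{GSBD}}
\newcommand{\sd}{\operatorname{dist}^{\pm}}
\newcommand{\Dsym}{D^{\operatorname{sym}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
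\newcommand{\Ts}{T_{strong}}

\begin{document}

\title[The Navier--Stokes equation for a liquid in vacuum]{Global existence and weak-strong uniqueness for the Navier--Stokes equation for a liquid in vacuum with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a finite mass of a viscous incompressible liquid which is surrounded by vacuum and subject to surface tension. Classical solutions of this free boundary problem may break down in finite time, for instance through self-contact of the surface. We prove that every initial domain of finite volume and perimeter and every square integrable initial velocity give rise to a global measure-valued varifold solution, and that every such solution agrees with the classical solution up to the first singularity of the latter. There is no restriction on the size of the data, the topology of the liquid, or the dimension. The proof has two main ingredients. The first is a trace estimate for velocity fields of generalized bounded deformation, which replaces Korn's inequality on the rough liquid domain. The second is a martingale construction of Lipschitz test functions whose divergence is carried by the vacuum. It yields a pressure estimate which allows the condition of zero pressure in the vacuum to pass to weak limits.
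\end{abstract}

\maketitle

\section{Introduction}

Drops of a liquid collide, enclose cavities, and break up. A description of their motion for all times therefore needs a weak notion of solution. For a viscous fluid filling the whole space, the model for such a theory is due to Leray \cite{Leray}: solutions exist globally for all data of finite energy, and they agree with the classical solution while there is one. For two viscous fluids separated by an interface with surface tension, the first statement was proved by Abels \cite{Abels} and the second by Fischer and Hensel \cite{FH}. For a single fluid bordering on vacuum, the global existence of solutions in any sense is recorded as an open problem in \cite[Section~1.1]{FH}, and we are not aware of a later solution.

In this paper we prove both statements for the one-fluid problem with surface tension, in a class of measure-valued varifold solutions. Theorem~\ref{ThmExistence} gives global existence for all data of finite energy. Theorem~\ref{ThmUniqueness} gives weak-strong uniqueness, together with a linear stability estimate.

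\subsection{The free boundary problem for a single fluid}

The liquid has unit density, viscosity $\mu>0$, and surface tension $\sigma>0$. It occupies a bounded open set $\Omega_v(t)\subset\Rd$, $d\geq2$, with boundary $I_v(t)$ and inner unit normal $n_v$. The velocity $v$, the pressure $q$, and the normal speed $V_n$ of the boundary satisfy
\begin{subequations}\label{FBP}
\begin{align}
\partial_tv+(v\cdot\nabla)v&=\nabla\cdot(2\mu\Dsym v-q\Id),\qquad\nabla\cdot v=0&&\text{in }\Omega_v(t),\label{FBPa}\\
(2\mu\Dsym v-q\Id)n_v&=\sigma(\nabla^{\tan}\cdot n_v)n_v&&\text{on }I_v(t),\label{FBPb}\\
V_n&=v\cdot n_v&&\text{on }I_v(t).\label{FBPc}
\end{align}
\end{subequations}
Neither $\Omega_v(t)$ nor its complement is assumed to be connected.

Local existence of strong solutions and global existence near equilibrium go back to Solonnikov \cite{Sol1,Sol2} and, for a fluid layer, to Beale \cite{Beale}. For large data, strong solutions need not be global. The surface may touch itself in finite time, as shown for $\sigma=0$ by Castro, C\'ordoba, Fefferman, Gancedo, and G\'omez-Serrano \cite{CCFGG} and by Coutand and Shkoller \cite{CS}, and for $\sigma>0$ by Giga and Gu \cite{GG}. The last paper also contains a recent account of the strong solution theory.

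\subsection{Weak solution concepts and relative entropies}

Following \cite{Abels}, we describe the surface by an oriented varifold. We compare it with a smooth surface by means of the interfacial relative entropy and the weighted volume error of \cite{FH}, which have since been applied to boundary contact \cite{HM} and to diffuse interface limits \cite{AFM}. The description of oscillations and concentrations of the velocity by measures is due to DiPerna and Majda \cite{DM}. Brenier, De~Lellis, and Sz\'ekelyhidi \cite{BDS} showed that it is compatible with weak-strong uniqueness.

In \cite{Abels,AFM,FH,HM}, density and viscosity are positive on both sides of the interface. The velocity then belongs to $H^1$ on a fixed domain, and the pressure is eliminated by solenoidal test functions. Both properties are lost for \eqref{FBP}. The dissipation controls only the symmetric gradient, and only on a set of finite perimeter, on which Korn's inequality and the trace inequality fail. Solenoidal test functions cannot distinguish an empty cavity from a bubble of pressurized gas. Section~\ref{SecStrategy} explains how we deal with these two difficulties.

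\section{Main results}

The notions of solution are given in Definitions~\ref{DefWeak} and~\ref{DefStrong} below.

\begin{theorem}[Global existence]\label{ThmExistence}
Let $d\geq2$ and $\mu,\sigma>0$. Let $\chi_0\in\BV(\Rd;\{0,1\})$, and let $u_0\in L^2(\Rd;\Rd)$ vanish outside of $\{\chi_0=1\}$. Then there exists a measure-valued varifold solution $(\chi,\nu,Q,V,P)$ to \eqref{FBP} on $[0,\infty)$ with initial data $(\chi_0,u_0)$, whose constants $\varepsilon_0$ and $C_0$ depend only on $d$.

For this solution, $\nu_t$ is a Dirac measure at almost every time $t$ at which $|V_t|=|\nabla\chi(t)|$.
\end{theorem}

\begin{theorem}[Weak-strong uniqueness and stability]\label{ThmUniqueness}
Let $(\chi,\nu,Q,V,P)$ be any measure-valued varifold solution with initial data $(\chi_0,u_0)$, and let $(\chi_v,v,q)$ be a strong solution on $[0,\Ts]$. Let $E$, $E_0$, and $\mathcal D$ be as in Proposition~\ref{PropREI}. There are $c,C>0$, depending only on the strong solution and on $d,\mu,\sigma,\varepsilon_0,C_0$, such that $E_0\leq c$ implies
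\begin{equation}\label{Stability}
E(T)+\int_0^T\mathcal D(t)\dd t\leq CE_0\qquad\text{for almost every }T\in(0,\Ts).
\end{equation}
In particular, if $\chi_0=\chi_v(0)$ and $u_0=\chi_0v(0)$, then for almost every $t\in(0,\Ts)$
\[
\chi(t)=\chi_v(t),\qquad\nu_t=\delta_{\chi_v(t)v(t)},\qquad Q_t=0,\qquad\mathrm dV_t=\delta_{n_v}\dd|\nabla\chi_v(t)|,
\]
and $P=1_{\{t>0\}}\chi_vq$ on $\{t<\Ts\}$.
\end{theorem}

Together, the two theorems show that every smooth solution can be continued past its first singularity for all times.

When two parts of the liquid touch, the velocity may jump across the contact set. We therefore work in Dal~Maso's space $\GSBD$ of generalized special functions of bounded deformation \cite{DalMaso}. A field $U$ in this space has an approximate symmetric gradient $e(U)$ and a rectifiable jump set $J_U$. The facts we need are stated in Theorem~\ref{ThmGSBD} in the appendix.

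\begin{definition}[Admissible velocity fields]
Let $\chi\in\BV(\Rd;\{0,1\})$ and $\Omega=\{\chi=1\}$. We denote by $\G(\chi)$ the vector space of all $U\in L^2(\Rd;\Rd)$ which vanish outside of $\Omega$, belong to $\GSBD$ on every ball, and satisfy $e(U)\in L^2(\Rd)$ and $\Hd(J_U)<\infty$. We write $K_U:=J_U\setminus\partial^*\Omega$.
\end{definition}

Fix once and for all a function $0\leq\phi\in C_{cpt}^\infty(B_{1/2}(0))$ with $\int\phi\dd x=1$. For an open ball $B=B_r(x_0)$ we set $\phi_B(x):=\phi((x-x_0)/r)$.

\begin{definition}[Measure-valued varifold solution]\label{DefWeak}
Consider
\begin{itemize}
\item an indicator function $\chi\in C([0,\infty);L^1(\Rd))$, bounded in $\BV(\Rd)$, with $\chi(0)=\chi_0$,
\item a measurable family $(\nu_t)_{t>0}$ of Borel probability measures on $L^2(\Rd;\Rd)$,
\item symmetric positive semidefinite measures $Q\in L_w^\infty((0,\infty);\mathcal M(\Rd;\R^{d\times d}))$,
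\item oriented varifolds $V\in L_w^\infty((0,\infty);\mathcal M(\Rd\times\Sd))$,
\item a distribution $P$ on $\Rd\times\R$ which is supported in $\{t\geq0\}$.
\end{itemize}
We write $\Omega(t):=\{\chi(t)=1\}$, $\av{f(U)}:=\int f(U)\dd\nu_t(U)$, and $u:=\av U$. The tuple $(\chi,\nu,Q,V,P)$ is a \emph{measure-valued varifold solution} with initial data $(\chi_0,u_0)$ if the following holds.

i) \emph{Incompressibility and transport.} For almost every $t$, $\nu_t$-almost every $U$ belongs to $\G(\chi(t))$ and satisfies $\tr e(U)=0$. In the sense of distributions,
\begin{equation}\label{Transport}
\partial_t\chi+\nabla\cdot u=0.
\end{equation}

ii) \emph{Momentum balance.} For all $\eta\in C_{cpt}^\infty(\Rd\times\R;\Rd)$,
\begin{equation}\label{Momentum}
\int u_0\cdot\eta(0)\dd x+\int_0^\infty\Big(\int u\cdot\partial_t\eta\dd x+\int\nabla\eta:\mathrm dM_t\Big)\dd t+P[\nabla\cdot\eta]=0,
\end{equation}
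where
\[
M_t:=\av{U\otimes U-2\mu e(U)}\dd x+Q_t-\sigma\int_\Sd(\Id-s\otimes s)\dd V_t(\cdot,s).
\]

iii) \emph{Energy inequality.} For almost every $T>0$,
\begin{equation}\label{Energy}
\mathcal E(T)+2\mu\int_0^T\!\!\int\av{|e(U)|^2}\dd x\dd t\leq\mathcal E_0:=\frac12\int|u_0|^2\dd x+\sigma|\nabla\chi_0|(\Rd),
\end{equation}
where $\mathcal E(t):=\frac12\int\av{|U|^2}\dd x+\frac12\tr Q_t(\Rd)+\sigma|V_t|(\Rd)$.

iv) \emph{Compatibility.} For almost every $t$, as measures on $\Rd$,
\begin{equation}\label{Compatibility}
\int_\Sd s\dd V_t(\cdot,s)=\nabla\chi(t),\qquad|\nabla\chi(t)|+\av{\Hd\llcorner K_U}\leq|V_t|.
\end{equation}

v) \emph{Vacuum condition.} There are $\varepsilon_0\in(0,\frac12)$ and $C_0<\infty$ with the following property. Call a ball $B$ \emph{nearly empty} at time $t$ if $|\Omega(t)\cap B|<\varepsilon_0|B|$. If $\vartheta\in C_{cpt}^\infty(\R)$ and a ball $B$ of radius $r$ is nearly empty at all times in $\supp\vartheta\cap[0,\infty)$, then
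\begin{equation}\label{Vacuum}
|P[\vartheta\phi_B]|\leq C_0\int_0^\infty|\vartheta|\,\Theta_t(B)\dd t+C_0r\Big(\int_0^\infty|\vartheta'|\int_B|u|\dd x\dd t+|\vartheta(0)|\int_B|u_0|\dd x\Big),
\end{equation}
where $\Theta_t:=\big(\av{|U|^2}+\mu|\av{e(U)}|\big)\dd x+\tr Q_t+\sigma|V_t|$.
\end{definition}

The averaged quantities are Borel functions of $(\chi,U)$ by Lemma~\ref{LemClosure}. Since $u$ vanishes outside of $\Omega(t)$, it is integrable, and \eqref{Transport} implies $|\Omega(t)|=|\Omega(0)|$.

\begin{remark}
If $\nu_t$ is a Dirac measure, $Q=0$, $V_t$ is the varifold of $\partial\Omega(t)$, and $P=\chi q$, then \eqref{Momentum} is the usual weak form of the momentum equation and of \eqref{FBPb}. Condition v) is a form of the relation $(1-\chi)P=0$ which makes sense for distributions. It bounds the mean pressure in a nearly empty ball by the stress and the momentum contained in that ball. By \eqref{Momentum} and \eqref{Vacuum}, $P$ vanishes on every open subset of $\Rd\times(0,\infty)$ on which $\chi$, $Q$, and $V$ vanish. This includes enclosed cavities.
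\end{remark}

\begin{remark}
Besides the varifold, Definition~\ref{DefWeak} contains two relaxations which are not needed for two fluids. The measure $\nu_t$ accounts for oscillations of the velocity in time. For the solutions of Theorem~\ref{ThmExistence}, these occur only when the varifold carries more area than $\partial^*\Omega(t)$. The measure $Q$ accounts for concentrations of kinetic energy, which do occur along sequences of smooth solutions. For $d=2$, the annulus $\{1<|x|<1+h\}$ rotating rigidly with angular velocity $(2\sigma/(h+h^2))^{1/2}$ solves \eqref{FBP}. As $h\to0$, its area tends to zero, its perimeter stays bounded, and its kinetic energy tends to $2\pi\sigma$. We do not prove that these relaxations can be dispensed with after the first singularity. The assumption $\sigma>0$ is used in both theorems.
\end{remark}

\begin{definition}[Strong solution]\label{DefStrong}
A triple $(\chi_v,v,q)$ is a \emph{strong solution} on $[0,\Ts]$ if $\chi_v(t)$ is the indicator function of a bounded open set $\Omega_v(t)$ with smooth boundary depending smoothly on $t\in[0,\Ts]$, the functions $v$ and $q$ are smooth on the closure of $\bigcup_t\Omega_v(t)\times\{t\}$, and \eqref{FBP} holds.
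\end{definition}

To compare the two solutions, we extend the strong solution to the vacuum. By Lemma~\ref{LemExtension}, $v$ has a smooth compactly supported extension to $\Rd\times[0,\Ts]$ such that
\begin{equation}\label{Sources}
\nabla\cdot v=\sum_{i}\vartheta_i(t)\phi_{B_i}(x),\qquad\overline{B_i}\cap\overline{\Omega_v(t)}=\emptyset\quad\text{for }t\in\supp\vartheta_i\cap[0,\Ts],
\end{equation}
with finitely many balls $B_i$ and functions $\vartheta_i\in C_{cpt}^\infty(\R)$. We extend $q$ smoothly, with $q=-1$ outside of a compact set. Let $\sd$ be the signed distance to $I_v(t)$, positive in $\Omega_v(t)$. Choose $r_c>0$ such that $\sd$ is smooth on $\{|\sd|\leq2r_c\}$ and $\sd<-r_c$ on $B_i$ for $t\in\supp\vartheta_i\cap[0,\Ts]$. As in \cite{FH}, we use an extended normal and a weight,
\[
\xi:=\bar\xi(\sd/r_c)\nabla\sd,\qquad\beta:=\bar\beta(\sd/r_c).
\]
Here $\bar\xi\in C_{cpt}^\infty(-1,1)$ satisfies $\bar\xi(0)=1$ and $0\leq\bar\xi(z)\leq1-z^2$ for $|z|<1$. The function $\bar\beta$ is smooth, odd, and nonincreasing, with $\bar\beta'(0)<0$ and $\bar\beta=-1$ on $[1,\infty)$. With $D_t:=\partial_t+v\cdot\nabla$ and $F:=\sigma\nabla\cdot\xi+\beta$, we define the smooth compactly supported fields
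\begin{align*}
S&:=2\mu\Dsym v-(q+F)\Id,\\
G&:=D_tv-\nabla\cdot(2\mu\Dsym v-q\Id),\\
\Xi&:=D_t\xi+(\nabla v)^T\xi-(\xi\cdot\nabla v\,\xi)\xi.
\end{align*}

\begin{proposition}[Relative entropy inequality]\label{PropREI}
In the situation of Theorem~\ref{ThmUniqueness}, set $W:=U-\chi v$, $\mathcal D:=\int\av{|e(W)|^2}\dd x$, and
\[
E:=\frac12\int\av{|W|^2}\dd x+\frac12\tr Q_t(\Rd)+\sigma\int(1-s\cdot\xi)\dd V_t+\int(\chi-\chi_v)\beta\dd x.
\]
Let $E_0$ be the same expression at $t=0$, formed with $\chi_0$, $\nu_0=\delta_{u_0}$, $Q_0=0$, and the oriented varifold of $\partial^*\Omega(0)$. Let $\lambda$ be smooth and nonincreasing on $[0,\infty)$, with $\lambda(0)=1$ and $\supp\lambda\subset[0,\Ts)$. Then
\begin{equation}\label{REI}
\int_0^\infty(-\lambda'E+2\mu\lambda\mathcal D)\dd t\leq E_0+\int_0^\infty\lambda\,(R_{adv}+R_{surTen}+R_{vol}+R_{stress})\dd t-P[\lambda\nabla\cdot v],
\end{equation}
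where
\begin{align*}
R_{adv}&:=-\int\av{W\otimes W}:\nabla v\dd x-\int\nabla v:\mathrm dQ_t-\int\av W\cdot G\dd x,\\
R_{surTen}&:=\sigma\int\big(\nabla\cdot v-(s-\xi)\cdot\nabla v\,(s-\xi)+(1-s\cdot\xi)\,\xi\cdot\nabla v\,\xi-s\cdot\Xi\big)\dd V_t,\\
R_{vol}&:=\int(\chi-\chi_v)D_t\beta\dd x+\int\chi\,(q+F)\nabla\cdot v\dd x,\\
R_{stress}&:=-\int\av{S:e(W)+W\cdot(\nabla\cdot S)}\dd x.
\end{align*}
\end{proposition}

\subsection*{Notation}
We write $(\nabla v)_{ij}=\partial_jv_i$ and $\Dsym v=\frac12(\nabla v+\nabla v^T)$. Matrices carry the Frobenius norm. Integrals without a domain extend over the whole space. The reduced boundary of $\Omega$ is $\partial^*\Omega$, and $n$ is its inner normal. An oriented varifold is a finite nonnegative measure $V$ on $\Rd\times\Sd$, and $|V|$ is its projection to $\Rd$. The symbol $L_w^\infty$ denotes bounded weakly-$*$ measurable families. The action $P[\varphi]$ depends only on the restriction of $\varphi$ to $\{t\geq0\}$. For a ball $B$, $\alpha B$ is the concentric ball with $\alpha$ times the radius. Finally, $\|\cdot\|$ is the $L^2$ norm in space.

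\section{Outline of the strategy}\label{SecStrategy}

\subsection{The viscous stress on a rough domain}
The terms $R_{adv}$, $R_{surTen}$, and $R_{vol}$ are directly bounded by $CE$. The term $R_{stress}$ is linear in $W$. Formally it equals $\int_{\partial^*\Omega}Sn\cdot W\dd\Hd$, and $Sn$ is small because of \eqref{FBPb}. However, the trace of $W$ need not be integrable. We write $S$ as a sum of tensors $f\,a\otimes a$ with constant vectors $a$. Each of these sees only the derivative of the scalar $W\cdot a$ in the direction $a$, and this scalar can be truncated. The truncation errors are quadratic in $W$. This gives Proposition~\ref{PropTrace}, whose constant does not depend on the domain. In the static setting, $\GSBD$ has been used for elastic bodies with voids by Crismale and Friedrich \cite{CF}.

\subsection{The pressure in the vacuum}
If a cavity of the strong solution changes its volume, then $v$ has no solenoidal extension, and the pressure enters \eqref{REI}. It is controlled by \eqref{Vacuum}. The main task in the existence proof is to establish \eqref{Vacuum} uniformly for approximate solutions, whose cavities may contain a fine spray of fast droplets.

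For this we need a test function $\zeta$ supported in $B$ with $\nabla\cdot\zeta=\phi_B$ on the liquid. It has to be Lipschitz, because the stress is only a measure. It also has to satisfy $\|\partial_t\zeta\|\leq C\|U\|$, because the velocity is only in $L^2$. The divergence equation with bounded data has in general no Lipschitz solution (see \cite{BB}), so the freedom to choose $\nabla\cdot\zeta$ in the vacuum must be used. At a fixed time, the problem is of the same nature as the theorem of Uy \cite{Uy}, which is proved by duality; see also \cite{DMM} for singular measures. Such arguments give no control of $\partial_t\zeta$.

In Lemma~\ref{LemTorus} we construct a nonlinear solution operator which is Lipschitz from $H^{-1}$ to $L^2$. We represent the gradient as the conditional expectation of a stochastic integral, as Gundy and Varopoulos \cite{GV} and Ba\~nuelos and M\'endez-Hern\'andez \cite{BM} did for singular integrals. The integral is slowed down as it approaches a threshold, by means of a martingale of the type introduced by Az\'ema and Yor \cite{AY}.

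\subsection{The approximation}
We penalize the divergence in the liquid only, so that the approximate pressure vanishes in the vacuum. We also add a small inertia term of high order. The approximate problem is then an ordinary differential equation in a Banach space.

\section{Geometric quantities and a trace estimate}

\subsection{Extension of the strong solution}

\begin{lemma}\label{LemExtension}
The velocity of a strong solution has a smooth compactly supported extension to $\Rd\times[0,\Ts]$ which satisfies \eqref{Sources}.
\end{lemma}

\begin{proof}
Let $v_1$ be any smooth extension, compactly supported in a large ball $B_*$, and let $\Psi^t$ be its flow. By \eqref{FBPc}, $\Psi^t(\Omega_v(0))=\Omega_v(t)$. Let $O_j$ be the finitely many components of $B_*\setminus\overline{\Omega_v(0)}$. Locally in time, $\Psi^t(O_j)$ contains a fixed closed ball. By a partition of unity in time, we thus find $\vartheta_i$ and $B_i$ such that $\overline{B_i}$ lies in one of the sets $\Psi^t(O_j)$ for $t\in\supp\vartheta_i\cap[0,\Ts]$, and such that
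\[
f:=\nabla\cdot v_1-\sum_i\vartheta_i\phi_{B_i}
\]
has vanishing integral over every $\Psi^t(O_j)$. Since $f$ vanishes in $\Omega_v(t)$ and outside of $B_*$, the functions $f_j:=1_{O_j}(f\circ\Psi^t)\det\nabla\Psi^t$ are smooth on $\Rd\times[0,\Ts]$. They have mean zero. Let $\mathcal B_j$ be the operator of Theorem~\ref{ThmBog} for $O_j$. The field $z:=\sum_j\mathcal B_jf_j$, extended by zero, is smooth. Its Piola transform $v_2:=(\nabla\Psi^tz/\det\nabla\Psi^t)\circ(\Psi^t)^{-1}$ vanishes in $\Omega_v(t)$ and satisfies $\nabla\cdot v_2=f$. We take $v:=v_1-v_2$.
\end{proof}

\subsection{Coercivity properties of the relative entropy}

Let $\varrho:=\min\{|\sd|/r_c,1\}$. Since $|\xi|\leq1-\varrho^2$, we have for all $s\in\Sd$
\begin{equation}\label{Coercive}
\tfrac12|s-\xi|^2\leq1-s\cdot\xi,\qquad\varrho^2\leq1-s\cdot\xi,\qquad(\chi-\chi_v)\beta\geq c|\chi-\chi_v|\varrho.
\end{equation}
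In particular, all four terms of $E$ are nonnegative. By \eqref{Compatibility},
\begin{equation}\label{Excess}
\int_{\partial^*\Omega(t)}(1-n\cdot\xi)\dd\Hd+\av{\Hd(K_U)}\leq\int(1-s\cdot\xi)\dd V_t\leq\frac{E(t)}\sigma.
\end{equation}

\begin{lemma}\label{LemGeometry}
We have
\[
|D_t\beta|+|\Xi|+|S\xi|\leq C\varrho,\quad|\xi\cdot\Xi|\leq C\varrho^2,\quad|G|\leq C(1-\chi_v)\varrho,\quad|\nabla\cdot v|\leq C(1-\chi_v)\varrho^2.
\]
Consequently, $|s\cdot\Xi|+|Ss|^2\leq C(1-s\cdot\xi)$ for all $s\in\Sd$.
\end{lemma}

\begin{proof}
By \eqref{FBPc}, $D_t\sd=0$ on $I_v(t)$. This gives the bound for $D_t\beta$. Since $\bar\xi'(0)=0$, it also gives $|D_t|\xi|^2|\leq C\varrho^2$. Hence
\[
\xi\cdot\Xi=\tfrac12D_t|\xi|^2+(1-|\xi|^2)\,\xi\cdot\nabla v\,\xi=O(\varrho^2).
\]
On $I_v(t)$, the vector $D_t\xi+(\nabla v)^T\xi=\nabla D_t\sd$ is normal. Thus $\Xi$ is normal there, and it vanishes because $\xi\cdot\Xi=0$. Moreover, on $I_v(t)$ we have $\xi=n_v$ and $F=\sigma\nabla^{\tan}\cdot n_v$, so that $S\xi=0$ by \eqref{FBPb}. The bounds for $\Xi$ and $S\xi$ follow by smoothness. The field $G$ vanishes in $\Omega_v(t)$ by \eqref{FBPa}, and $\nabla\cdot v$ vanishes unless $\sd<-r_c$. The last claim follows from \eqref{Coercive} upon writing $s=(s-\xi)+\xi$.
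\end{proof}

\subsection{A trace estimate on sets of finite perimeter}

Let $W\in\G(\chi)$. At $\Hd$-almost every point of $J_W\cap\partial^*\Omega$ the two sets have the same normal up to sign, and the outer trace of $W$ is zero. We denote the inner trace by $W^+$, and we set $W^+:=0$ on $\partial^*\Omega\setminus J_W$.

Let $a\in\Sd$, $f\in C_{cpt}^1(\Rd)$, and let $\tau\in C^1(\R)$ be bounded and Lipschitz with $\tau(0)=0$. By Theorem~\ref{ThmGSBD}~a), we may apply the one-dimensional chain rule to $f\tau(W\cdot a)$ on almost every line parallel to $a$. Integrating over the lines and using the area formula on $J_W$, we obtain
\begin{multline}\label{GaussGreen}
\Big|\int\big(f\tau'(W\cdot a)\,a\cdot e(W)a+\tau(W\cdot a)\,a\cdot\nabla f\big)\dd x+\int_{\partial^*\Omega}f\tau(W^+\cdot a)\,a\cdot n\dd\Hd\Big|\\
\leq2\|f\|_{L^\infty}\|\tau\|_{L^\infty}\Hd(K_W).
\end{multline}

\begin{proposition}\label{PropTrace}
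Let $\xi\in C_{cpt}^1(\Rd;\Rd)$ and $S\in C_{cpt}^1(\Rd;\R_{sym}^{d\times d})$. There is a constant $C$, depending only on $d$ and the $C^1$ norms of $\xi$ and $S$, such that for all $\chi\in\BV(\Rd;\{0,1\})$ and all $W\in\G(\chi)$
\[
\Big|\int\big(S:e(W)+W\cdot(\nabla\cdot S)\big)\dd x\Big|\leq\int_{\partial^*\Omega}|Sn|^2\dd\Hd+C\mathcal N,
\]
where
\[
\mathcal N:=\int_{\partial^*\Omega}|n-\xi|^2\dd\Hd+\Hd(K_W)+\|W\|^2+\|W\|\,\|e(W)\|.
\]
\end{proposition}

\begin{proof}
{\bf Step 1: The truncated trace.} Apply \eqref{GaussGreen} with $f=a\cdot\xi$ and $\tau(z)=z^2/(1+z^2)$. We have $\tau(z)\leq\min\{z^2,1\}$, $|\tau'(z)|\leq2|z|$, and $2(a\cdot\xi)(a\cdot n)\geq(a\cdot n)^2-|n-\xi|^2$. Therefore
\[
\int_{\partial^*\Omega}\frac{(a\cdot n)^2(a\cdot W^+)^2}{1+|W^+|^2}\dd\Hd\leq\int_{\partial^*\Omega}(a\cdot n)^2\tau(W^+\cdot a)\dd\Hd\leq C\mathcal N.
\]
For $y\in\Rd$, the average of $(a\cdot n)^2(a\cdot y)^2$ over $a\in\Sd$ is $(|y|^2+2(n\cdot y)^2)/(d(d+2))$. Averaging over $a$ thus gives
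\begin{equation}\label{TruncatedTrace}
\int_{\partial^*\Omega}\min\{|W^+|^2,1\}\dd\Hd\leq C\mathcal N.
\end{equation}

{\bf Step 2: Integration by parts.} Fix unit vectors $a_j$ such that the tensors $a_j\otimes a_j$ form a basis of $\R_{sym}^{d\times d}$, and write $S=\sum_jf_j\,a_j\otimes a_j$. Then
\[
S:e(W)+W\cdot(\nabla\cdot S)=\sum_j\big(f_j\,a_j\cdot e(W)a_j+(W\cdot a_j)\,a_j\cdot\nabla f_j\big).
\]
Now choose $\tau$ with $\tau(z)=z$ for $|z|\leq1$, $|\tau|\leq2$, and $0\leq\tau'\leq1$. Then $|\tau(z)-z|\leq z^2$ and $|\tau'(z)-1|\leq|z|$. Sum \eqref{GaussGreen} over the pairs $(f_j,a_j)$. The sum of the volume integrals differs from the integral to be estimated by at most $C\mathcal N$. The boundary integrand $\sum_jf_j\tau(W^+\cdot a_j)\,a_j\cdot n$ equals $Sn\cdot W^+$ where $|W^+|\leq1$, and it is bounded by $C$ elsewhere. In both cases its modulus is at most $|Sn|^2+C\min\{|W^+|^2,1\}$. We conclude by \eqref{TruncatedTrace}.
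\end{proof}

\section{Weak-strong uniqueness}

We use Proposition~\ref{PropREI}, which is proved in Section~\ref{SecREI}.

\begin{proof}[Proof of Theorem~\ref{ThmUniqueness}]
{\bf Step 1: The remainder terms.} By \eqref{Coercive} and Lemma~\ref{LemGeometry},
\[
R_{adv}+R_{surTen}+R_{vol}\leq CE.
\]
For the last term of $R_{adv}$ we have used that $W$ vanishes outside of $\Omega(t)$ and that $\int\chi|G|^2\dd x\leq CE$. Next, $W=U-\chi v\in\G(\chi)$, and $K_W=K_U$ up to an $\Hd$-null set. We apply Proposition~\ref{PropTrace} and integrate with respect to $\nu_t$. By \eqref{Excess} and Lemma~\ref{LemGeometry},
\[
R_{stress}\leq CE+CE^{1/2}\mathcal D^{1/2}\leq CE+\tfrac\mu2\mathcal D.
\]

{\bf Step 2: The pressure.} The function $E_{vol}(t):=\int(\chi-\chi_v)\beta\dd x$ is continuous. Let $0<\delta<\min\{1,\varepsilon_0\min_i|B_i|\}$, assume $E_0<\delta$, and let $T_*\in(0,\Ts]$ be maximal such that $E_{vol}\leq\delta$ on $[0,T_*]$.

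Let $t\in\supp\vartheta_i\cap[0,T_*]$. Then $\chi_v=0$, $\beta=1$, and $\xi=0$ on $B_i$. Hence $m_i:=|\Omega(t)\cap B_i|\leq\delta$, and $B_i$ is nearly empty. For almost every such $t$ we have $|\nabla\chi|(B_i)\leq|V_t|(B_i)\leq E/\sigma$, so the relative isoperimetric inequality gives
\[
m_i\leq\delta^{1/d}m_i^{(d-1)/d}\leq C\delta^{1/d}E.
\]
Writing $U=W+\chi v$, we deduce
\[
\int_{B_i}|u|\dd x\leq m_i^{1/2}(2E)^{1/2}+Cm_i\leq C\delta^{1/(2d)}E,\qquad\Theta_t(B_i)\leq CE+CE^{1/2}\mathcal D^{1/2}.
\]
In the same way, $|\vartheta_i(0)|\int_{B_i}|u_0|\dd x\leq CE_0$. Let $\supp\lambda\subset[0,T_*)$. By \eqref{Sources} and by \eqref{Vacuum} with $\vartheta=\lambda\vartheta_i$,
\[
|P[\lambda\nabla\cdot v]|\leq CE_0+\int_0^\infty\lambda\big(CE+\tfrac\mu2\mathcal D\big)\dd t+C\delta^{1/(2d)}\int_0^\infty|\lambda'|E\dd t,
\]
with $C$ independent of $\delta$. We fix $\delta$ such that $C\delta^{1/(2d)}\leq\frac12$.

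{\bf Step 3: Conclusion.} We insert these bounds into \eqref{REI}, absorb the last term, and let $\lambda$ tend to $1_{[0,T]}$. Since $E$ is bounded, we obtain for almost every $T<T_*$
\[
\frac12E(T)+\mu\int_0^T\mathcal D\dd t\leq CE_0+C\int_0^TE\dd t.
\]
Gronwall's lemma gives \eqref{Stability} on $(0,T_*)$, with a constant $C_1\geq1$ independent of $T_*$. If $E_0\leq c:=\delta/(2C_1)$, then $E_{vol}\leq\delta/2$ on $[0,T_*]$, and so $T_*=\Ts$.

If the initial data coincide, then $E_0=0$ and hence $E=0$ almost everywhere. This identifies $\chi$, $\nu$, and $Q$. By \eqref{Coercive}, $V_t$ is concentrated on $\{(x,n_v(x,t)):x\in I_v(t)\}$, and \eqref{Compatibility} determines its weight. Finally, consider the distribution $P-1_{\{t>0\}}\chi_vq$ on $\{t<\Ts\}$. It annihilates all divergences by \eqref{Momentum} and \eqref{FBP}. By \eqref{Vacuum} it also annihilates all functions $\vartheta\phi_B$, where $B$ is a fixed ball which never meets the liquid. By Theorem~\ref{ThmBog}, every test function is a sum of two functions of these types. Hence the distribution vanishes.
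\end{proof}

\section{Test functions adapted to the vacuum}

In this section all constants depend only on $d$.

\subsection{The construction on the torus}

Let $\T:=\Rd/(2\mathbb Z)^d$. In this subsection it carries the normalized Lebesgue measure.

\begin{lemma}\label{LemTorus}
There are $c_0,C>0$ and a map which assigns to every measurable $h\colon\T\to[0,1]$ with $\int_\T h\leq c_0$ a field $Z(h)\in W^{1,\infty}(\T;\Rd)$, such that $Z(0)=0$ and
\begin{gather}
|\nabla Z(h)|\leq C,\qquad0\leq1+\nabla\cdot Z(h)\leq4(1-h)\qquad\text{almost everywhere},\label{Z1}\\
\|\nabla Z(h)-\nabla Z(h')\|\leq C\|h-h'\|,\label{Z2}\\
\|Z(h)-Z(h')\|\leq C\|h-h'\|_{H^{-1}(\T)}.\label{Z3}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to consider smooth $h$. Indeed, if $h_j$ are mollifications of a general $h$, then $Z(h_j)$ converges in $H^1$ by \eqref{Z2} and \eqref{Z3}, and all assertions pass to the limit.

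{\bf Step 1: Preliminaries.} Let $(X_s)_{s\in[0,1]}$ be a Brownian motion on $\T$ with generator $\frac12\Delta$, filtration $(\mathcal F_s)$, and uniformly distributed starting point. Every $X_s$ is then uniformly distributed. For smooth $f$ let $\hat f(s,\cdot):=e^{(1-s)\Delta/2}f$. We write $\hat f_s$ and $\nabla\hat f_s$ for the values at $(s,X_s)$. Then $\mathrm d\hat f_s=\nabla\hat f_s\cdot\mathrm dX_s$. It\^o's isometry and Doob's inequality give
\begin{equation}\label{Heat1}
\EE\int_0^1|\nabla\hat f_s|^2\dd s\leq\|f\|^2,\qquad\EE\sup_s|\hat f_s|^2\leq4\|f\|^2,
\end{equation}
and an expansion in Fourier series gives
\begin{equation}\label{Heat2}
\int_0^1\big((1-s)\|\nabla\hat f(s,\cdot)\|^2+\|\hat f(s,\cdot)\|^2\big)\dd s\leq C\|f\|_{H^{-1}}^2.
\end{equation}
Let $\theta:=\hat h$. Then $0\leq\theta\leq1$ and $|\nabla\theta_s|^2\leq C/(1-s)$. Since the heat kernel at time one is bounded, we can choose $c_0$ such that $\theta_0\leq\frac14$. For every continuous adapted process $Y$ we have
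\begin{equation}\label{Carleson}
\EE\int_0^1|Y_s|^2|\nabla\theta_s|^2\dd s\leq\EE\sup_s|Y_s|^2.
\end{equation}
Indeed, for $l>0$ let $\tau_l$ be the first time at which $|Y|^2\geq l$. On $\{\tau_l\leq1\}$ we have
\[
\EE\Big[\int_{\tau_l}^1|\nabla\theta_s|^2\dd s\,\Big|\,\mathcal F_{\tau_l}\Big]=\EE[\theta_1^2-\theta_{\tau_l}^2\,|\,\mathcal F_{\tau_l}]\leq1.
\]
Hence the left-hand side of \eqref{Carleson} is at most $\int_0^\infty\mathbb P(\tau_l\leq1)\dd l$, which is the right-hand side.

{\bf Step 2: Definition of $Z$.} Let $0<\epsilon\leq1/(32\sqrt d)$ be a constant to be fixed in Step~4. Let $\Pi$ be a smooth compactly supported map of $\R^{d\times d}$ to itself with $|\Pi|\leq2$ and $\Pi(A)=A$ for $|A|\leq1$. We define a matrix process $A$ and a scalar process $N$ by $A_0=0$, $N_0=\frac12$, and
\begin{equation}\label{SDE}
\mathrm dA_s=\epsilon\,b_s\otimes\mathrm dX_s,\qquad\mathrm dN_s=\big(2(1-\theta_s)\nabla\theta_s+2\epsilon\,\Pi(A_s)^Tb_s\big)\cdot\mathrm dX_s,
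\end{equation}
where
\[
\kappa_s:=8\Big(1-\max_{s'\leq s}N_{s'}\Big)_+,\qquad H_s:=-2\kappa_s(1-\theta_s)\big(\Id+2\epsilon\kappa_s\Pi(A_s)^T\big)^{-1},\qquad b_s:=H_s\nabla\theta_s.
\]
The process $\kappa$ is nonincreasing, and $\kappa_0=4$. Thus $|2\epsilon\kappa\Pi(A)|\leq\frac12$, the inverse exists, and $|b|\leq16|\nabla\theta|$. The coefficients of \eqref{SDE} are bounded and Lipschitz with respect to the supremum norm of the path of $(A,N)$. Hence there is a unique continuous solution \cite[Chapter~V, Theorem~7]{Protter}. The matrix $H$ has been chosen such that
\begin{equation}\label{bN}
b_s\cdot\mathrm dX_s=-\kappa_s\dd N_s.
\end{equation}
We define $Z=Z(h)$ by
\[
Z(X_1):=-\EE\Big[\int_0^1b_s\dd s\,\Big|\,X_1\Big].
\]
Clearly $Z(0)=0$. By the Markov property, every smooth vector field $w$ satisfies
\begin{equation}\label{Zdual}
\int_\T Z\cdot w=-\EE\int_0^1b_s\cdot\hat w_s\dd s.
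\end{equation}
For a smooth function $\varphi$, this and It\^o's isometry yield
\[
-\int_\T Z\otimes\nabla\varphi=\EE\int_0^1b_s\otimes\nabla\hat\varphi_s\dd s=\epsilon^{-1}\EE[A_1\varphi(X_1)].
\]
In other words,
\begin{equation}\label{gradZ}
\nabla Z(X_1)=\epsilon^{-1}\EE[A_1\,|\,X_1].
\end{equation}

{\bf Step 3: Proof of \eqref{Z1}.} Up to the first time at which $|A|=1$, It\^o's formula gives
\[
N_s-|A_s|^2-(2\theta_s-\theta_s^2)=\frac12-(2\theta_0-\theta_0^2)+\int_0^s\big(|\nabla\theta|^2-d\epsilon^2|b|^2\big)\dd s'\geq0,
\]
and therefore
\begin{equation}\label{Domination}
N_s\geq\theta_s+|A_s|^2.
\end{equation}
If $|A|$ reaches the value one, then $N\geq1$ at that time. From then on $\kappa=0$ and $b=0$, so $A$ is constant. Hence $|A|\leq1$ and \eqref{Domination} hold on all of $[0,1]$. By \eqref{gradZ}, $|\nabla Z|\leq1/\epsilon$.

Consider the Az\'ema--Yor process $g:=\kappa(1-N)-\kappa^2/16$. It satisfies $g_0=1$ and
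\[
\mathrm dg=-\kappa\dd N+(1-N-\kappa/8)\dd\kappa=-\kappa\dd N,
\]
because $\kappa$ decreases only when $N=1-\kappa/8$. By \eqref{bN}, $g=1+\epsilon^{-1}\tr A$. Where $\kappa>0$ we have $1-N\geq\kappa/8$, so $g\geq0$. By \eqref{Domination}, $g\leq4(1-\theta)$. Since $\theta_1=h(X_1)$, taking the trace in \eqref{gradZ} completes the proof of \eqref{Z1}.

{\bf Step 4: Stability of the processes and proof of \eqref{Z2}.} Let primes denote the objects constructed from $h'$ with the same Brownian motion. Set $\omega:=\theta-\theta'$ and $Y_s:=\sup_{s'\leq s}(|A_{s'}-A'_{s'}|+|N_{s'}-N'_{s'}|)$. Then $|\kappa-\kappa'|\leq8Y$ and $|H-H'|\leq C(|\omega|+Y)$. In \eqref{SDE}, every term which depends on $(A,N)$ carries a factor $\epsilon$. Doob's inequality therefore gives, with $C$ independent of $\epsilon$,
\begin{equation}\label{Ybound}
\EE Y_s^2\leq C\,\EE\int_0^s\big(|\nabla\omega|^2+|\nabla\theta|^2\omega^2+\epsilon^2|\nabla\theta|^2Y^2\big)\dd s'.
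\end{equation}
All terms are finite because $h$ and $h'$ are smooth. For $s=1$, \eqref{Carleson} and \eqref{Heat1} yield
\[
\EE Y_1^2\leq C\|h-h'\|^2+C\epsilon^2\,\EE Y_1^2.
\]
If instead we integrate \eqref{Ybound} over $s\in(0,1)$ and use $(1-s)|\nabla\theta_s|^2\leq C$ and \eqref{Heat2}, we get
\[
\int_0^1\EE Y_s^2\dd s\leq C\|h-h'\|_{H^{-1}}^2+C\epsilon^2\int_0^1\EE Y_s^2\dd s.
\]
We fix $\epsilon$ so small that the last terms in both inequalities can be absorbed. The first inequality and \eqref{gradZ} give \eqref{Z2}. The second inequality and \eqref{Heat2} give
\begin{equation}\label{Hdiff}
\EE\int_0^1|H_s-H'_s|^2\dd s\leq C\|h-h'\|_{H^{-1}}^2.
\end{equation}

{\bf Step 5: A weighted gradient estimate.} Let $\rho$ be a smooth probability density on $\T$, and set $\bar H(s,y):=\EE[H_s\rho(y-X_s)]$. Note that $|\bar H|\leq C$. We claim that for every smooth vector field $w$
\begin{equation}\label{Weighted}
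\int_0^1\!\!\int_\T|\hat w|^2|\nabla\bar H|^2\dd y\dd s\leq C\|w\|^2,
\end{equation}
with $C$ independent of $\rho$. In this step $H$ stands for one entry of the matrix. It is a smooth function of $(\theta,\kappa,A)$, which ranges in a compact set. By It\^o's formula, $\mathrm dH=k\cdot\mathrm dX+\mathrm dL$, where $L$ is continuous and of finite variation, and
\[
|k|^2\dd s+|\mathrm dL|\leq C\big(|\nabla\theta|^2\dd s+|\mathrm d\kappa|\big).
\]
Set $\bar k(s,y):=\EE[k_s\rho(y-X_s)]$ and $\bar L(s,y):=\EE\int_0^s\rho(y-X)\dd L$. Applying It\^o's formula to $H\rho(y-X)$ and taking expectations, we find
\[
\mathrm d\bar H=\big(\tfrac12\Delta\bar H-\nabla\cdot\bar k\big)\dd s+\mathrm d\bar L.
\]
Here $\bar H$ is smooth in $y$, and continuous and of finite variation in $s$. Since $(\partial_s+\frac12\Delta)|\hat w|^2=|\nabla\hat w|^2$, it follows that
\[
\mathrm d\int_\T\bar H^2|\hat w|^2=\int_\T\big(-|\hat w|^2|\nabla\bar H|^2+\bar H^2|\nabla\hat w|^2+2\bar k\cdot\nabla(\bar H|\hat w|^2)\big)\dd s+2\int_\T\bar H|\hat w|^2\dd\bar L.
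\]
We integrate over $s$ and use Young's inequality and \eqref{Heat1}. This bounds the left-hand side of \eqref{Weighted} by
\[
C\|w\|^2+C\int_\T\int_0^1|\hat w|^2\big(|\bar k|^2\dd s+|\mathrm d\bar L|\big)\dd y.
\]
Since $\EE\rho(y-X_s)=1$, we have $|\bar k|^2\leq\EE[|k|^2\rho(y-X)]$. The last integral is thus at most
\[
C\int_\T\rho(z)\,\EE\int_0^1|\hat w(s,X_s+z)|^2\big(|\nabla\theta_s|^2\dd s+|\mathrm d\kappa_s|\big)\dd z.
\]
We use \eqref{Carleson}, the bound $\int_0^1|\mathrm d\kappa|\leq4$, and \eqref{Heat1} for $w(\cdot+z)$. They show that this is at most $C\|w\|^2$, which proves \eqref{Weighted}.

{\bf Step 6: Proof of \eqref{Z3}.} By \eqref{Zdual},
\[
\int_\T(Z(h')-Z(h))\cdot w=\EE\int_0^1\hat w_s\cdot(H_s-H'_s)\nabla\theta'_s\dd s+\EE\int_0^1\hat w_s\cdot H_s\nabla\omega_s\dd s.
\]
The first term is bounded by $C\|h-h'\|_{H^{-1}}\|w\|$. This follows from the Cauchy--Schwarz inequality, \eqref{Hdiff}, \eqref{Carleson} for $\theta'$, and \eqref{Heat1}. The second term is the limit, as $\rho$ tends to the Dirac measure, of
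\[
\int_0^1\!\!\int_\T\hat w\cdot\bar H\nabla\omega\dd y\dd s=-\int_0^1\!\!\int_\T\omega\,\nabla\cdot(\bar H^T\hat w)\dd y\dd s.
\]
By \eqref{Heat1}, \eqref{Heat2}, and \eqref{Weighted}, it satisfies the same bound.
\end{proof}

\subsection{Localization to a ball}

\begin{proposition}\label{PropCorrector}
There are $\varepsilon_0\in(0,\frac12)$ and $C>0$ with the following property. To every ball $B$ of radius $r$ and every indicator function $\chi$ with $\int_B\chi\dd x<\varepsilon_0|B|$ one can assign a Lipschitz vector field $\zeta=\zeta_B[\chi]$ on $\Rd$, vanishing outside of $\frac12B$, such that:
\begin{itemize}
\item[a)] $|\nabla\zeta|\leq C$, $|\zeta|\leq Cr$, and $0\leq\phi_B-\nabla\cdot\zeta\leq C(1-\chi)$ almost everywhere.
\item[b)] The map $\chi\mapsto\zeta_B[\chi]$ is uniformly continuous from $L^1(B)$ to $H^1(\Rd)$.
\item[c)] Let $I$ be a compact interval, and let $\chi\in C(I;L^1)$ satisfy the above assumption at all times. If $\partial_t\chi+\nabla\cdot U=f$ with $U,f\in L^2(I;L^2)$, then $\zeta_B[\chi]\in H^1(I;L^2)$, and for almost every $t\in I$
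\[
\|\partial_t\zeta_B[\chi]\|\leq C\|U\|_{L^2(\frac34B)}+Cr\|f\|.
\]
\end{itemize}
\end{proposition}

\begin{proof}
By translation and by the scaling $\zeta\mapsto r\zeta(\cdot/r)$ we may assume $B=B_1(0)$, which we regard as a subset of $\T$. Fix $\psi\in C_{cpt}^\infty(\frac34B;[0,1])$ with $\psi=1$ on $\frac12B$. For small $\varepsilon_0$, the field $Z:=Z(\psi\chi)$ is defined. By \eqref{Z3} with $h'=0$, we have $\|Z\|\leq C\varepsilon_0^{1/2}$. Hence $\|Z\|_{W^{1,\infty}}\leq C$, and for small $\varepsilon_0$
\[
\gamma:=1-\int\nabla\phi\cdot Z\dd x\geq\frac12.
\]
Let $\mathcal B$ be the operator of Theorem~\ref{ThmBog} for $\frac12B$, and set
\[
\zeta:=\gamma^{-1}\big(\mathcal B[\nabla\phi\cdot Z-(1-\gamma)\phi]-\phi Z\big).
\]
The argument of $\mathcal B$ has mean zero and is bounded in $W_0^{1,2d}(\frac12B)$. Its image is bounded in $W_0^{2,2d}(\frac12B)\subset W^{1,\infty}(\Rd)$. Moreover,
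\[
\phi-\nabla\cdot\zeta=\gamma^{-1}\phi\,(1+\nabla\cdot Z).
\]
Thus a) follows from \eqref{Z1}. On the set of fields under consideration, the map $Z\mapsto\zeta$ is Lipschitz from $H^1$ to $H^1$ and from $L^2$ to $L^2$. Hence b) follows from \eqref{Z2}. Finally, c) follows from \eqref{Z3} and the identity $\partial_t(\psi\chi)=-\nabla\cdot(\psi U)+U\cdot\nabla\psi+\psi f$.
\end{proof}

\section{Global existence}

This section contains the proof of Theorem~\ref{ThmExistence}. The constant $\varepsilon_0$ is the one from Proposition~\ref{PropCorrector}.

\subsection{The approximate problem}

Fix an integer $m>\frac d2+2$, so that $H^m:=H^m(\Rd;\Rd)$ embeds into $C_b^2$. Choose $u_0^k\in C_{cpt}^\infty(\Rd;\Rd)$ with $u_0^k\to u_0$ in $L^2$. Set $\ell_k:=k^{-2}$, and choose $\delta_k>0$ with
\begin{equation}\label{Parameters}
\delta_k\big(\|u_0^k\|_{H^m}^2+\ell_k^{-2m}\big)\to0.
\end{equation}
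Let $\Omega_0:=\{\chi_0=1\}$. We look for a velocity $u_k(t)\in H^m$ with $u_k(0)=u_0^k$ and its flow $\Phi_k$, given by $\partial_t\Phi_k=u_k\circ\Phi_k$ and $\Phi_k(0)=\mathrm{id}$. With $\Omega_k(t):=\Phi_k(t)(\Omega_0)$, we require for all $\eta\in H^m$
\begin{multline}\label{Scheme}
\delta_k(\partial_tu_k,\eta)_{H^m}+\int_{\Omega_k}\big(\partial_tu_k+(u_k\cdot\nabla)u_k+\tfrac12(\nabla\cdot u_k)u_k\big)\cdot\eta\dd x\\
+\int_{\Omega_k}\big(2\mu\Dsym u_k:\nabla\eta+k(\nabla\cdot u_k)(\nabla\cdot\eta)\big)\dd x+\sigma\int_{\partial^*\Omega_k}(\Id-n_k\otimes n_k):\nabla\eta\dd\Hd=0.
\end{multline}
The penalty term and the correction $\frac12(\nabla\cdot u_k)u_k$ are those of Temam \cite{Temam}, restricted to the liquid.

The maps $\Phi\in\mathrm{id}+C_b^1(\Rd;\Rd)$ with $\inf\det\nabla\Phi>0$ form an open set. They are proper local diffeomorphisms, and hence diffeomorphisms of $\Rd$. The integrals in \eqref{Scheme} can be pulled back to $\Omega_0$ and $\partial^*\Omega_0$, both of which have finite measure; see \cite[Proposition~17.1]{Maggi}. Since $H^m\subset C_b^2$, the terms containing $\partial_tu_k$ define a coercive bilinear form on $H^m$ which is locally Lipschitz in $\Phi_k$. The other terms define an element of the dual of $H^m$ which is locally Lipschitz in $(u_k,\Phi_k)$. The map $(u,\Phi)\mapsto u\circ\Phi\in C_b^1$ is locally Lipschitz as well. The Picard--Lindel\"of theorem gives a local solution, with an existence time depending only on bounds for $\|u\|_{H^m}$, $\nabla\Phi$, and $(\nabla\Phi)^{-1}$.

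Let $\chi_k$ be the indicator function of $\Omega_k$, and set
\[
U_k:=\chi_ku_k,\qquad f_k:=\chi_k\nabla\cdot u_k,\qquad p_k:=-kf_k.
\]
Then $U_k\in\G(\chi_k)$, $e(U_k)=\chi_k\Dsym u_k$, and $\Hd(K_{U_k})=0$. We take $\eta=u_k$ in \eqref{Scheme}. The transport theorem and the first variation of the perimeter \cite[Theorem~17.5]{Maggi} give
\begin{equation}\label{EnergyK}
\frac{\delta_k}2\|u_k(T)\|_{H^m}^2+\frac12\|U_k(T)\|^2+\sigma|\nabla\chi_k(T)|(\Rd)+\int_0^T\big(2\mu\|e(U_k)\|^2+k\|f_k\|^2\big)\dd t=\mathcal E_0^k,
\end{equation}
where $\mathcal E_0^k\to\mathcal E_0$ by \eqref{Parameters}. For fixed $k$, this bounds $u_k$ in $H^m$, and hence $\nabla\Phi_k$ and $(\nabla\Phi_k)^{-1}$ on bounded time intervals. The solution is therefore global. Moreover, $\|f_k\|_{L^2L^2}\leq Ck^{-1/2}$ and $\|p_k\|_{L^2L^2}\leq Ck^{1/2}$.

We have $\partial_t\chi_k+\nabla\cdot U_k=f_k$. For $\eta$ of class $H^1$ in time with values in $H^m$, \eqref{Scheme} becomes
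\begin{multline}\label{MomentumK}
\frac{\mathrm d}{\mathrm dt}\Big(\int U_k\cdot\eta\dd x+\delta_k(u_k,\eta)_{H^m}\Big)=\int U_k\cdot\partial_t\eta\dd x+\int\nabla\eta:\mathrm dM^k_t+\int p_k\nabla\cdot\eta\dd x\\
+\delta_k(u_k,\partial_t\eta)_{H^m}+\frac12\int f_kU_k\cdot\eta\dd x,
\end{multline}
where $M^k_t:=(U_k\otimes U_k-2\mu e(U_k))\dd x-\sigma(\Id-n_k\otimes n_k)|\nabla\chi_k|$.

\subsection{Passage to the limit}

\begin{lemma}\label{LemClosure}
Let $\chi_j\to\chi$ in $L^1(\Rd)$, $U_j\in\G(\chi_j)$, and $U_j\rightharpoonup U$ in $L^2$. Assume that $\|e(U_j)\|$ and $\Hd(J_{U_j}\cup\partial^*\Omega_j)$ are bounded. Then $\chi\in\BV(\Rd;\{0,1\})$, $U\in\G(\chi)$, $e(U_j)\rightharpoonup e(U)$ in $L^2$, and for every continuous $\varphi\geq0$
\[
\int_{J_U\cup\partial^*\Omega}\varphi\dd\Hd\leq\liminf_{j\to\infty}\int_{J_{U_j}\cup\partial^*\Omega_j}\varphi\dd\Hd.
\]
\end{lemma}

\begin{proof}
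All assertions but the last follow from the lower semicontinuity of the perimeter and from Theorem~\ref{ThmGSBD}~b) on large balls. For all but countably many $y\in\Rd$, the set $\{x\in\partial^*\Omega:U^+(x)=-y\}$ is $\Hd$-null. For such $y$ we have $J_{U+y\chi}=J_U\cup\partial^*\Omega$ and $J_{U_j+y\chi_j}\subset J_{U_j}\cup\partial^*\Omega_j$, up to null sets. Theorem~\ref{ThmGSBD}~b) for the sequence $U_j+y\chi_j$ gives the last assertion when $\varphi$ is replaced by the indicator function of an open set. The general case follows from the layer cake formula and Fatou's lemma.
\end{proof}

In what follows we pass to subsequences without relabeling.

\emph{The domain.} Since $|\frac{\mathrm d}{\mathrm dt}|\Omega_k||\leq|\Omega_k|^{1/2}\|f_k\|$, we have $|\Omega_k(t)|\to|\Omega_0|$ locally uniformly in $t$. On every interval $[0,T]$, $\chi_k$ is bounded in $\BV$, and $\partial_t\chi_k$ is bounded in $L^2H^{-1}$. By the Aubin--Lions lemma, $\chi_k\to\chi$ in $C([0,T];L_{loc}^1)$. Also $U_k\rightharpoonup u$ weakly-$*$ in $L^\infty L^2$. Thus \eqref{Transport} holds, and $u\in L^\infty L^1$. It follows that $|\Omega(t)|=|\Omega_0|$. No volume is lost at infinity, and so $\chi_k\to\chi$ in $C([0,T];L^1(\Rd))$ for every $T$.

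\emph{The velocity.} Let $\Lambda$ be a common bound for $\|U_k(t)\|$ and $|\nabla\chi_k(t)|(\Rd)$. Let $\mathcal X$ be the closed ball of radius $\Lambda$ in $L^2(\Rd;\Rd)$ with the weak topology. It is compact and metrizable. Hence the maps $t\mapsto U_k(t)\in\mathcal X$ generate a Young measure $(\nu_t)$, and $\av U=u$.

Let $\mathcal A\subset L^1\times\mathcal X$ be the set of pairs $(\tilde\chi,U)$ with $\tilde\chi\in\BV(\Rd;\{0,1\})$, $U\in\G(\tilde\chi)$, and $\Hd(J_U\cup\partial^*\tilde\Omega)\leq\Lambda$. Let $\mathcal J$ be a functional on $[0,T]\times\mathcal A$ such that $\mathcal J\geq-C(1+\|e(U)\|)$, and such that $\mathcal J$ is lower semicontinuous along sequences with bounded $\|e(U)\|$. We claim that $(\chi(t),U)\in\mathcal A$ for $\nu_t$-almost every $U$ and almost every $t$, and that
\begin{equation}\label{LSC}
\int_0^T\av{\mathcal J(t,\chi(t),U)}\dd t\leq\liminf_{k\to\infty}\int_0^T\mathcal J(t,\chi_k(t),U_k(t))\dd t.
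\end{equation}
Indeed, let $\alpha>0$, and extend $\mathcal J+\alpha\|e(U)\|^2$ by $+\infty$ to the metric space $[0,T]\times L^1\times\mathcal X$. This functional is bounded below, and it is lower semicontinuous by Lemma~\ref{LemClosure}. It is therefore an increasing limit of bounded Lipschitz functionals. For each of these the integrals converge, by the definition of $\nu$ and the uniform convergence of $\chi_k$. Hence \eqref{LSC} holds for $\mathcal J+\alpha\|e(U)\|^2$. The choice $\mathcal J=0$ gives the first claim. By \eqref{EnergyK}, the limit $\alpha\to0$ gives the second.

We apply \eqref{LSC} to several functionals. The choice $\mathcal J=\|\tr e(U)\|^2$ completes the proof of i). The choices $\mathcal J=\pm\int\Psi(t):e(U)\dd x$, with a test tensor field $\Psi$, show that $e(U_k)\rightharpoonup\av{e(U)}$ in $L^2L^2$. We define $Q$ and $V$ by the weak-$*$ limits
\[
U_k\otimes U_k\dd x\rightharpoonup\av{U\otimes U}\dd x+Q_t,\qquad\delta_{n_k}\dd|\nabla\chi_k|\rightharpoonup\mathrm dV_t
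\]
in $L_w^\infty((0,\infty);\mathcal M)$. Let $\varphi\geq0$ be a test function in space and time, and let $a\in\Rd$. The choice $\mathcal J=\int\varphi(U\cdot a)^2\dd x$ shows that $Q_t$ is positive semidefinite. The choice $\mathcal J=\int_{J_U\cup\partial^*\tilde\Omega}\varphi\dd\Hd$ gives the inequality in \eqref{Compatibility}. The identity in \eqref{Compatibility} is linear and passes to the limit. Finally, we multiply \eqref{EnergyK} by a nonnegative test function $\lambda(T)$ and integrate. The lower semicontinuity of the total mass and \eqref{LSC} for $\mathcal J=\|e(U)\|^2\int_t^\infty\lambda$ give \eqref{Energy}. This proves iii) and iv).

\subsection{The pressure}

Let $B$ be a ball of radius $r$ which is nearly empty for $\chi$ on a compact interval $I\subset[0,\infty)$. For large $k$ the same is true for $\chi_k$. Let $\rho_k$ be a standard mollifier on the scale $\ell_k$, and set on $I$
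\[
\zeta_{B,k}:=\rho_k*\zeta_B[\chi_k].
\]
For large $k$ this field is supported in $\frac34B$. By Proposition~\ref{PropCorrector}, with $C=C(d)$,
\begin{equation}\label{zeta1}
\begin{gathered}
|\nabla\zeta_{B,k}|\leq C,\qquad|\zeta_{B,k}|\leq Cr,\qquad\|\partial_t\zeta_{B,k}\|\leq C\|U_k\|_{L^2(\frac34B)}+Cr\|f_k\|,\\
\zeta_{B,k}\to\zeta_B[\chi]\quad\text{in }C(I;H^1).
\end{gathered}
\end{equation}
Since $\zeta_B[\chi_k]$ is bounded in $H^1(I;L^2)$, \eqref{Parameters} gives
\begin{equation}\label{zeta2}
\delta_k^{1/2}\|\zeta_{B,k}\|_{H^1(I;H^m)}\leq C\delta_k^{1/2}\ell_k^{-m}\to0.
\end{equation}
Proposition~\ref{PropCorrector}~a) and the perimeter bound yield, with a constant depending on $B$,
\[
\|\chi_k(\phi_B-\nabla\cdot\zeta_{B,k})\|\leq\|\phi_B-\rho_k*\phi_B\|+C\|\chi_k(1-\rho_k*\chi_k)\|\leq C\ell_k^{1/2}=C/k.
\]
Since $p_k=\chi_kp_k$ and $\|p_k\|_{L^2L^2}\leq Ck^{1/2}$, we obtain
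\begin{equation}\label{zeta3}
\int p_k(\phi_B-\nabla\cdot\zeta_{B,k})\dd x\to0\qquad\text{in }L^2(I).
\end{equation}

Set $P_k[\varphi]:=\int_0^\infty\!\int p_k\varphi\dd x\dd t$, and let $\vartheta$ and $B$ be as in condition v). By the continuity of $\chi$, a relative neighborhood of $\supp\vartheta\cap[0,\infty)$ is covered by finitely many intervals $I$ as above. We use $\eta=\vartheta\zeta_{B,k}$ in \eqref{MomentumK} and integrate over $(0,\infty)$. The terms containing $\delta_k$ or $f_k$ tend to zero by \eqref{EnergyK}, \eqref{zeta1}, and \eqref{zeta2}. With \eqref{zeta1} and \eqref{zeta3} we get
\begin{align*}
|P_k[\vartheta\phi_B]|\leq{}&C\int_0^\infty|\vartheta|\Big(\int_{\frac34B}|U_k|^2\dd x+\sigma|\nabla\chi_k|(\tfrac34B)\Big)\dd t+Cr|\vartheta(0)|\int_B|U_k(0)|\dd x\\
&+\Big|\int_0^\infty\!\!\int\big(\vartheta'U_k\cdot\zeta_{B,k}-2\mu\vartheta\,e(U_k):\nabla\zeta_{B,k}\big)\dd x\dd t\Big|+o(1),
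\end{align*}
with $C=C(d)$. In the second line, $U_k$ and $e(U_k)$ converge weakly, while $\zeta_{B,k}$ converges strongly in $H^1$. The integral therefore converges to the same expression with $u$, $\av{e(U)}$, and $\zeta_B[\chi]$. In the first line we insert a continuous cutoff between $\frac34B$ and $B$ and use the definitions of $Q$ and $V$. Hence $\limsup_k|P_k[\vartheta\phi_B]|$ is bounded by the right-hand side of \eqref{Vacuum}, with $C_0=C_0(d)$.

Now fix a ball $B$ with $\varepsilon_0|B|>|\Omega_0|$. It is nearly empty at all times. By Theorem~\ref{ThmBog}, every test function on $\Rd\times\R$ has the form $\varphi=\vartheta\phi_B+\nabla\cdot\eta$, with $\vartheta$ and $\eta$ smooth and compactly supported. By the last estimate and \eqref{MomentumK}, $P_k[\varphi]$ is bounded in $k$. Thus $(P_k)$ is bounded in $\mathcal D'(\Rd\times\R)$, and a subsequence converges to a distribution $P$ supported in $\{t\geq0\}$. It satisfies \eqref{Vacuum}. Passing to the limit in \eqref{MomentumK} with a fixed test function gives \eqref{Momentum}. This proves ii) and v).

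\subsection{Absence of oscillations}

It remains to prove the last assertion of Theorem~\ref{ThmExistence}. We use two kinds of test fields $\eta_k$ on a compact interval $I\subset[0,\infty)$. The first is a fixed solenoidal field $\eta_k=\eta\in C_{cpt}^\infty(\Rd;\Rd)$. For the second, let $B$ and $B'$ be balls of radii $r$ and $r'$ which are nearly empty on $I$. Choose $\eta_*\in C_{cpt}^\infty(\Rd;\Rd)$ with $\nabla\cdot\eta_*=r^{-d}\phi_B-(r')^{-d}\phi_{B'}$, and set
\[
\eta_k:=\eta_*-r^{-d}\zeta_{B,k}+(r')^{-d}\zeta_{B',k}.
\]
Then $\eta_k\to\eta$ in $C(I;H^1)$, where
\[
\nabla\cdot\eta=g_B-g_{B'},\qquad g_B:=r^{-d}\big(\phi_B-\nabla\cdot\zeta_B[\chi]\big).
\]
By Proposition~\ref{PropCorrector}, $g_B$ is a probability density supported in $B$ and bounded by $Cr^{-d}$.

In both cases, the right-hand side of \eqref{MomentumK} with the test field $\eta_k$ is bounded in $L^2(I)$, by \eqref{EnergyK} and \eqref{zeta1}--\eqref{zeta3}. Hence $t\mapsto\int U_k\cdot\eta\dd x$ converges uniformly along a subsequence to a continuous function $y$. The definition of $\nu$ then gives $\int_I\av{|\int U\cdot\eta\dd x-y|^2}\dd t=0$. Therefore
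\begin{equation}\label{Orthogonal}
\int(U-u(t))\cdot\eta(t)\dd x=0\qquad\text{for }\nu_t\text{-almost every }U\text{ and almost every }t\in I.
\end{equation}
We apply this to a countable dense family of solenoidal fields, and to all balls and intervals with rational data. Fix $t$ and $U$ outside of the exceptional sets. The fields of the first kind show that $U-u(t)=\nabla\pi_U$ for some $\pi_U\in H_{loc}^1(\Rd)$. Those of the second kind show that $\int\pi_Ug_B\dd x$ has the same value for all rational balls $B$ which are nearly empty at time $t$. We normalize this value to zero. Let $x$ be a Lebesgue point of $\pi_U$ at which $\Omega(t)$ has density zero. All sufficiently small balls containing $x$ are nearly empty, and shrinking them gives $\pi_U(x)=0$. Thus $\pi_U=0$ almost everywhere outside of $\Omega(t)$. Since $|\Omega(t)|<\infty$, Sobolev's inequality gives $\pi_U\in H^1(\Rd)$.

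Assume now that $|V_t|=|\nabla\chi(t)|$. By \eqref{Compatibility}, $\Hd(K_U)=0$ for $\nu_t$-almost every $U$. Let $U$ and $U'$ be two such fields, and set $w:=U-U'=\nabla\pi$ with $\pi:=\pi_U-\pi_{U'}$. On almost every line parallel to the $i$-th axis, the section of $\Omega(t)$ is, up to a null set, a finite union of bounded intervals whose endpoints form the section of $\partial^*\Omega(t)$; see \cite[Theorem~G]{CCF}. By Theorem~\ref{ThmGSBD}~a), $w_i$ is of class $H^1$ on each of these intervals, with derivative $e(w)_{ii}$. The function $\pi$ is of class $H^1$ on the line and vanishes at the endpoints. We integrate by parts on the intervals, integrate over the lines, and sum over $i$. This gives
\[
\int|w|^2\dd x=\int w\cdot\nabla\pi\dd x=-\int\pi\tr e(w)\dd x=0.
\]
Hence $\nu_t$ is a Dirac measure. The proof of Theorem~\ref{ThmExistence} is complete.\qed

\section{Derivation of the relative entropy inequality}\label{SecREI}

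\begin{proof}[Proof of Proposition~\ref{PropREI}]
Since $U=\chi U$ and $\int s\cdot\xi\dd V_t=-\int\chi\nabla\cdot\xi\dd x$, we have
\[
E=\mathcal E-\int u\cdot v\dd x+\int\chi\big(\tfrac12|v|^2+F\big)\dd x-\int\chi_v\beta\dd x,
\]
and the same identity holds for $E_0$. We treat the four terms in turn. We multiply \eqref{Energy} by $-\lambda'\geq0$ and integrate. We test \eqref{Momentum} with $\lambda v$. We test \eqref{Transport} with $\lambda(\frac12|v|^2+F)$, which is allowed because $F$ is constant outside of a compact set and the volume is conserved. Finally, $\frac{\mathrm d}{\mathrm dt}\int\chi_v\beta\dd x=\int\chi_vD_t\beta\dd x$. The sum of these relations is
\[
-\int_0^\infty\lambda'E\dd t\leq E_0+\int_0^\infty\lambda\,(T_1+T_2+T_3+T_4)\dd t-P[\lambda\nabla\cdot v],
\]
where
\begin{align*}
T_1&:=\int\av{(\chi v-U)\cdot\partial_tv+(v-U)\cdot(U\cdot\nabla)v}\dd x-\int\nabla v:\mathrm dQ_t,\\
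T_2&:=-2\mu\int\av{e(U):(e(U)-\Dsym v)}\dd x,\\
T_3&:=\sigma\int(\nabla\cdot v-s\cdot\nabla v\,s)\dd V_t+\sigma\int\chi D_t(\nabla\cdot\xi)\dd x,\\
T_4&:=\int(\chi-\chi_v)D_t\beta\dd x+\int\av W\cdot\nabla F\dd x.
\end{align*}
Both $U$ and $e(U)$ vanish almost everywhere outside of $\Omega(t)$. Inserting $U=W+\chi v$ and $e(U)=e(W)+\chi\Dsym v$, we find
\begin{align*}
T_1&=-\int\av W\cdot D_tv\dd x-\int\av{W\otimes W}:\nabla v\dd x-\int\nabla v:\mathrm dQ_t,\\
T_2&=-2\mu\mathcal D-2\mu\int\Dsym v:\av{e(W)}\dd x.
\end{align*}
By the definitions of $G$ and $S$, and because $\tr e(W)=-\chi\nabla\cdot v$, we have
\[
D_tv-\nabla F=G+\nabla\cdot S,\qquad2\mu\Dsym v:e(W)=S:e(W)-\chi(q+F)\nabla\cdot v.
\]
It follows that $T_1+T_2+T_4=-2\mu\mathcal D+R_{adv}+R_{vol}+R_{stress}$.

Since $\nabla\cdot v=0$ in a neighborhood of $\supp\xi$, we have $D_t(\nabla\cdot\xi)=\nabla\cdot(D_t\xi-\nabla v\,\xi)$. By \eqref{Compatibility},
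\[
T_3=\sigma\int\big(\nabla\cdot v-s\cdot\nabla v\,s-s\cdot D_t\xi+s\cdot\nabla v\,\xi\big)\dd V_t.
\]
Inserting $s\cdot D_t\xi=s\cdot\Xi-\xi\cdot\nabla v\,s+(s\cdot\xi)\,\xi\cdot\nabla v\,\xi$ gives $T_3=R_{surTen}$. This proves \eqref{REI}.
\end{proof}

\section{Appendix}

Let $O\subset\Rd$ be bounded and open. A measurable field $U\colon O\to\Rd$ belongs to $\GSBD(O)$ if two conditions hold. First, there is a finite measure which dominates the total variation of $a\cdot\nabla(\tau(U\cdot a))$ for all $a\in\Sd$ and all $\tau\in C^1(\R)$ with $|\tau|\leq\frac12$ and $0\leq\tau'\leq1$. Second, for every $a\in\Sd$ and almost every $y\perp a$, the slice $U_y^a(z):=U(y+za)\cdot a$ is locally a special function of bounded variation. This is a vector space which contains $\operatorname{SBV}(O;\Rd)$.

\begin{theorem}[{Dal Maso \cite[Theorems~6.2, 8.1, 9.1, 11.3]{DalMaso}}]\label{ThmGSBD}
a) Let $U\in\GSBD(O)$. Then $J_U$ is countably $(d-1)$-rectifiable, and $U$ has an approximate symmetric gradient $e(U)\in L^1(O)$. For every $a\in\Sd$ and almost every $y\perp a$, the absolutely continuous part of the derivative of $U_y^a$ is $a\cdot e(U)(y+za)a$. The jump points of $U_y^a$ lie in the section of $J_U$. At every point of this section, the one-sided limits of $U_y^a$ are the components in the direction $a$ of the corresponding one-sided traces of $U$.

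b) Let $U_j\in\GSBD(O)$ be such that $\|U_j\|_{L^2(O)}+\|e(U_j)\|_{L^2(O)}+\Hd(J_{U_j})$ is bounded. Then a subsequence converges almost everywhere to some $U\in\GSBD(O)$, with $e(U_j)\rightharpoonup e(U)$ in $L^2(O)$ and $\Hd(J_U)\leq\liminf_j\Hd(J_{U_j})$.
\end{theorem}

Part b) is also contained in \cite[Theorem~1.1]{CC}. We further use the following properties of Bogovski\u\i's operator.

\begin{theorem}[{\cite[Theorem~2.4]{BS}}]\label{ThmBog}
Let $O\subset\Rd$ be a bounded connected Lipschitz domain. There is a linear operator $\mathcal B$ on functions with mean zero in $O$ such that $\nabla\cdot\mathcal Bf=f$. It maps $C_{cpt}^\infty(O)$ to $C_{cpt}^\infty(O;\Rd)$, and it is bounded from $W_0^{j,p}(O)$ to $W_0^{j+1,p}(O;\Rd)$ for all $j\geq0$ and $1<p<\infty$.
\end{theorem}

\end{document}
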